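# Finiteness of Tate–Shafarevich groups of modular abelian surfaces of analytic rank zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a modular abelian surface over $\mathbb Q$ with $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$. We prove that if $L(A,1)\neq0$, then $A(\mathbb Q)$ and the whole Tate–Shafarevich group of $A$ are finite. Nothing is assumed about the reduction of $A$, or about its residual Galois representation, at any prime. The main ingredient is an explicit reciprocity law for the $\mathrm{GSp}_4$ Euler system in weight $(2,2)$ which involves no Hecke operator at $p$.

## 1. Introduction

Kolyvagin [Ko] proved that a modular elliptic curve over $\mathbb Q$ with non-zero central $L$-value has finite Mordell–Weil and Tate–Shafarevich groups. The same holds for modular abelian varieties of $\mathrm{GL}_2$-type [KL, Ka]. These proofs reach every prime $p$ because the Tate module occurs in the étale cohomology of a modular curve.

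The next case is that of abelian surfaces with no extra endomorphisms, for which the relevant group is $\mathrm{GSp}_4$. Loeffler, Skinner and Zerbes [LSZ] constructed an Euler system for this group, and Loeffler and Zerbes [LZ1] related it to the $p$-adic $L$-function of [LPSZ]. In [LZ2] they deduce from $L(A,1)\ne0$ that $A(\mathbb Q)$ and $\text{Ш}(A)[p^\infty]$ are finite. They assume that $p$ is a good ordinary prime with large Galois image, and that $A$ is "deformable" at $p$, a conjectural smoothness property of the eigenvariety.

These restrictions arise because $A$ corresponds to Siegel modular forms of weight $(2,2)$, which occur only in coherent cohomology. The Euler system has to be carried there along a Hida family. Graham and Rockwood [GR], motivated by the wish to treat every prime, construct the related $p$-adic $L$-functions for $\mathrm{GSp}_4\times\mathrm{GL}_2$ in Coleman families. However, their small slope condition is empty in weight $(2,2)$, and at a prime of bad reduction there may be no finite slope refinement at all.

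In this article we give an argument that uses no refinement, and so applies to all primes.

### 1.1. Statement of main results

Let $A/\mathbb Q$ be an abelian surface with $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$. We call $A$ *modular* if there is a globally generic cuspidal automorphic representation $\pi$ of $\mathrm{GSp}_4(\mathbb A)$, with trivial central character, such that:

- $\pi_\infty$ is the generic limit of discrete series of weight $(2,2)$;
- $L(\pi_\ell,s-\frac12)=L_\ell(A,s)$ for almost all $\ell$.

**Theorem A.** *If $A$ is modular and $L(A,1)\neq0$, then $A(\mathbb Q)$ and $\text{Ш}(A/\mathbb Q)$ are finite.*

We know of no surface with $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$ for which the finiteness of $\text{Ш}$ had been proved. Modularity is known for a positive proportion of genus two Jacobians [BCGP].

To deal with almost all primes at once, we prove an integral bound. Proposition 2.3.1 provides a level $N$, an auxiliary prime $c$, a coherent class $\eta$ and a period $\mathcal P(\eta,\Phi)\in\mathbb Q^\times$, all independent of $p$.

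**Theorem B.** *Let $A$ be as in Theorem A. Suppose that $p\nmid 6cN$, that $\eta$ is $p$-integral, and that the image of Galois on $T_pA$ is $\mathrm{GSp}_4(\mathbb Z_p)$. Then*
$$\operatorname{length}_{\mathbb Z_p}\operatorname{Sel}_{p^\infty}(A/\mathbb Q)\le v_p(\mathcal P(\eta,\Phi)).$$

Both results rest on a reciprocity law. Let $Y$ be a Siegel threefold. In §2.4 we attach to each tame datum $\delta$ an étale class $z(\delta)$ on $Y$, built from Siegel units, and a period $\mathcal P(\eta,\delta)$, built from Eisenstein series of weight one.

**Theorem C.** *Let $p$ be any prime, and let $\eta$ be any class in $H^2(X,\omega(-D))$. After shrinking the level at $p$, there are a finite extension $L/\mathbb Q_p$, a class $\xi\in H^3_c(Y_L,\mathcal F\widehat\otimes\mathcal O_{\mathbb C_p})$ and a constant $\gamma\neq0$ such that, for every $\delta$,*
$$\operatorname{Tr}(\xi\cup z(\delta))=\gamma\cdot\mathcal P(\eta,\delta)\cdot\log\varepsilon\qquad\text{in }H^1(L,\mathbb C_p).$$

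Here $X$ is a toroidal compactification of $Y$ with boundary $D$, $\mathcal F$ is a module of analytic functions, and $\varepsilon$ is the cyclotomic character.

*Remark 1.1.1.* We do not prove the leading term formula of Birch and Swinnerton-Dyer. In particular, we do not compare $\mathcal P(\eta,\Phi)$ with $L(A,1)$ divided by the real period of $A$.

### 1.2. Method of proof

The Hodge–Tate map gives a linear form $F$ on the exterior square of the universal Tate module. Integrating Siegel units against $1/F$ produces Eisenstein series of weight one, so one would like to set $\xi=\eta\cup F^{-1}\log\varepsilon$. The function $1/F$ has poles. However, $\log\varepsilon$ is locally a coboundary modulo $F$, so the *class* $F^{-1}\log\varepsilon$ extends across them. This proves Theorem C.

The class $\xi$ need not be a Hecke eigenvector, so we do not obtain an Euler system for $T_pA$. Instead we show that the Kolyvagin derivatives of the classes $z(\delta)$ satisfy a linear relation over an analytic Hecke algebra. Such a relation can be checked at points of regular weight, where the classes are motivic. Pairing it with $\xi$ shows that the period is a multiple of a determinant which computes the Selmer group of $A$.

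Several ideas come from elsewhere.

- The determinant relation is a form of the rigidity of Kolyvagin systems, due to Mazur and Rubin [MR].
- Patching Kolyvagin primes along an ultrafilter is due to Sweeting [Sw]; see also [LZ3].
- The use of the Hodge–Tate map is modelled on [AIS, Sc2]. The role of Sen theory in singular weight was shown in [Pa1, BCGP], and the analyticity argument in §4 is Pan's [Pa2].
- Appendix A proves, by a different method, an analogue of the bounded torsion theorem of [AHTW].

A different reciprocity law, in the regular weight $(3,3)$, is given in [LO]. We do not use the reciprocity law of [LZ1].

### 1.3. Notation

- $G=\mathrm{GSp}_4$ acts on the lattice with basis $e_1,\dots,e_4$, where $\langle e_1,e_4\rangle=\langle e_2,e_3\rangle=1$. Its similitude character is $\nu$.
- $H=\mathrm{GL}_2\times_{\mathbb G_m}\mathrm{GL}_2$ is the subgroup preserving $W_1=\langle e_1,e_4\rangle$ and $W_2=\langle e_2,e_3\rangle$.
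- $C=\mathbb C_p$, the character $\varepsilon$ has Hodge–Tate weight $1$, and $\mathrm{Fr}_\ell$ is arithmetic Frobenius.
- $V=V_pA$. By Serre [Se], the image of Galois is open in $\mathrm{GSp}_4(\mathbb Q_p)$ for all $p$, and is $\mathrm{GSp}_4(\mathbb Z_p)$ for almost all $p$.
- Étale cohomology with $p$-adic coefficients is the inverse limit of the groups with torsion coefficients.
- If $x$ is a point of a ring, *near $x$* means after inverting one element that does not vanish at $x$.

## 2. Shimura varieties, periods and Euler system classes

### 2.1. The Shimura varieties

For neat $K\subset G(\mathbb A_f)$, let $Y(K)$ be the Siegel threefold over $\mathbb Q$. Let $X^*(K)$ be its minimal compactification, with boundary ideal $\mathcal I$, and let $X(K)$ be a smooth toroidal compactification, with boundary $D$. Put $\omega=\det\omega_{\mathcal A^\vee}$, where $\mathcal A$ is the universal abelian surface. Since $\omega^3(-D)$ is the canonical bundle, Grauert–Riemenschneider vanishing gives
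$$H^2(X(K),\omega(-D))=H^2(X^*(K),\omega\otimes\mathcal I).$$
A class is *$p$-integral* if it comes from the right-hand group over $\mathbb Z_{(p)}$.

For $K_H\subset H(\mathbb A_f)\cap gKg^{-1}$, we write $\iota_g:Y_H(K_H)\to Y(K)$ for the natural finite map from the Shimura surface of $H$.

### 2.2. Eisenstein series

View Schwartz functions $\Phi$ on $\mathbb A_f^2$ as functions on the adelic Tate module of the universal elliptic curve $\mathcal E$. By [Ka, §§1, 3], there is a weight one Eisenstein series $E_\Phi\in H^0(\omega_{\mathcal E})$ and, if $\Phi(0)=0$, a Siegel unit $g_\Phi$. Both are linear and equivariant in $\Phi$. On the Tate curve, with the second coordinate in the multiplicative direction,
$$\mathsf q\tfrac{d}{d\mathsf q}\log g_\Phi=\mathrm{const}-\sum_{uu'>0}|u|\,\Phi'(u,u')\,\mathsf q^{uu'},\qquad E_\Phi=\mathrm{const}-\sum_{uu'>0}\operatorname{sgn}(u)\,\Phi'(u,u')\,\mathsf q^{uu'}.\tag{2.2.1}$$
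Here $u,u'\in\mathbb Q$, and $\Phi'$ is the Fourier transform in the second variable.

For a prime $\ell$, define $\Phi^{[\ell]}$ by dividing the $\ell$-component of the argument by $\ell$. Define $\langle\ell\rangle\Phi$ by multiplying the other components by $\ell$. The operator $\langle\ell\rangle$ has finite order on each $\Phi$, and
$$E_{\Phi^{[\ell]}}=\ell^{-1}E_{\langle\ell\rangle\Phi}.\tag{2.2.2}$$

Let $c\ge5$ be prime. We call $\Phi$ *$c$-smoothed* if it is the product of $c^2\operatorname{ch}(\mathbb Z_c^2)-\operatorname{ch}(c^{-1}\mathbb Z_c^2)$ and an integer-valued function $\Phi^c$ away from $c$. If also $\Phi^c(0)=0$, then $g_\Phi$ is canonically a unit with no denominator, since it is a product of values of Kato's function ${}_c\theta$.

### 2.3. Periods

Let $\eta\in H^2(X(K),\omega(-D))$, and let $\Phi=\Phi_1\otimes\Phi_2$ be fixed by $K_H$. By the Kodaira–Spencer isomorphism, $\iota_g^*\eta\cdot E_{\Phi_1}E_{\Phi_2}$ is a class in $H^2(\Omega^2)$ of a toroidal compactification of $Y_H(K_H)$. Its trace is called a *period*. For $g=1$ and $K_H=K\cap H(\mathbb A_f)$, we denote it by $\mathcal P(\eta,\Phi)$.

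**Proposition 2.3.1.** *Let $A$ be as in Theorem A. There are a principal level $N$ and a $\mathbb Q$-rational class $\eta$, with the Hecke eigenvalues of $\pi$ outside $N$, with the following property. For each prime $c\nmid 6N$ there are $c$-smoothed $\Phi_1,\Phi_2$, spherical outside $cN$, with $\mathcal P(\eta,\Phi)\ne0$.*

*Proof.* The transfer of $\pi$ to $\mathrm{GL}_4$ [CKPS] is cuspidal. Otherwise it would be a sum of two forms of weight two, and $V$ would be reducible. By Radziwiłł–Yang [RY], there is therefore an odd Dirichlet character $\chi$ with $L(\pi\otimes\chi,\frac12)\neq0$.

Take $\eta$ in the part of coherent cohomology defined by $\pi$, and Eisenstein series of characters $\chi^{-1}$ and $\chi$. The period is then a non-zero multiple of Novodvorsky's integral. This integral is $L(\pi,\frac12)L(\pi\otimes\chi,\frac12)$ times a product of normalised local integrals. The finite ones are non-zero for suitable data, and the archimedean one is non-zero by Moriyama's formula. See [LPSZ, §§8–10], and [LZ2, §3] for weight $(2,2)$.

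By linearity we may take $\eta$ rational and the $\Phi_i$ integer-valued. By (2.2.2), smoothing acts on the Eisenstein series as $c^2-c\langle c\rangle^{-1}$. This operator is invertible, so we can compensate for it at the primes dividing $N$. ∎

We enlarge $N$ so that it has two distinct odd prime factors and is divisible by the bad primes of $A$.

### 2.4. The étale classes

Fix a prime $p$, choose $c\ne p$, and let $S$ be the set of primes dividing $cNp$.

Let $\tilde\Phi_i$ be an integer-valued multiple of $(p-\langle p\rangle)^{-1}\Phi_i$, and replace $\Phi_i$ by $\tilde\Phi_i-\tilde\Phi_i^{[p]}$. By (2.2.2) the period stays non-zero, and the $p$-components now vanish near $0$. The group $H(\mathbb Q_p)$ is transitive on pairs of non-zero vectors. So the $p$-component of $\Phi$ is a combination of translates of $\operatorname{ch}(B_1\times B_2)$, where
$$B_i=e_i+p^mW_i(\mathbb Z_p)$$
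and $m\geq2$ is large. After passing to one term and translating $\eta$ at $p$, we may assume that $\Phi_i=\Phi_i^p\otimes\operatorname{ch}(B_i)$.

Let $Y=Y(K^pK_p)$. Here $K^p$ is the prime-to-$p$ part of the principal level $N$, and $K_p$ is a principal congruence subgroup of level at least $p^{m+2}$ that fixes $\eta$. Shrinking $K_p$ multiplies all periods by a positive integer.

Consider the cone of vectors $v\in\wedge^2\mathbb Z_p^4$ with $v_{14}+v_{23}=0$ and $v\wedge v=0$. Let $\mathbb B$ be the four-dimensional rigid polydisc $\{v\equiv e_1\wedge e_2\bmod p^m\}$ in this cone. Put
$$\mathcal F=\mathcal O^+(\mathbb B),\qquad\mathcal D=\operatorname{Hom}(\mathcal F,\mathbb Z_p).$$
Then $K_p$ acts trivially on $\mathcal D/p$. Let $\mathcal D_a$ be the $\mathbb Q_p$-dual of the space of homogeneous polynomials of degree $a$ on the cone. It is the irreducible representation of highest weight $(a,a)$. Polynomials without constant term are dense in $\mathcal F[1/p]$, because $v_{12}^{p^n}\to1$.

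A *tame datum* $\delta=(g,K_H^p,\Phi^p,\Omega)$ consists of:

- an element $g\in G(\mathbb A_f^p)$ and a compact open subgroup $K_H^p\subset H(\mathbb A_f^p)\cap gK^pg^{-1}$;
- a pair of $c$-smoothed functions $\Phi_i^p$ fixed by $K_H^p$;
- an open and closed subscheme $\Omega$ of $Y_H(K_H^pH(\mathbb Z_p))_{\mathbb Q_p}$.

The Kummer classes of the units $g_{\Phi^p_i\otimes\phi}$, for $\phi$ locally constant on $B_i$, form a class $\mathcal{EI}_i$ of degree one. Its coefficients are $\mathbb Z_p(1)$-valued measures on $B_i$. We push $\mathcal{EI}_1\cup\mathcal{EI}_2$ forward along $(w_1,w_2)\mapsto w_1\wedge w_2$, restrict to the preimage of $\Omega$ at level $K_H^p(K_p\cap H)$, and apply $\iota_{g*}$. This defines
$$z(\delta)\in H^4(Y_{\mathbb Q_p},\mathcal D(3)).$$
Let $\mathcal P(\eta,\delta)$ be the period of $\eta$ against the $\Phi_i^p\otimes\operatorname{ch}(B_i)$ over the same subscheme. Our choices give a datum $\delta_0$ with $\mathcal P(\eta,\delta_0)\neq0$.

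The spherical Hecke algebra $\mathbb T$ outside $S$, over $\mathbb Z_p$, acts on formal combinations of data by pullback and pushforward. We have
$$z(t\delta)=t\,z(\delta),\qquad\mathcal P(\eta,t\delta)=x(t)\,\mathcal P(\eta,\delta),\tag{2.4.1}$$
where $x:\mathbb T\to\mathbb Z_p$ is the eigensystem of $\eta$ for the transposed action.

### 2.5. Results in regular weight

We use three known results.

**(R1)** [FC, VII.4] For $\ell\notin S$, the spin Hecke polynomial $P_\ell\in\mathbb T[X]$, suitably normalised, annihilates $\mathrm{Fr}_\ell$ on $H^*(Y_{\overline{\mathbb Q}},\Lambda(3))$ for every finite smooth $\mathbb Z_p[K_p]$-module $\Lambda$.

With coefficients $\mathcal D_a$, the roots of $P_\ell$ pair off with product $\ell^{2a+3}$ times a root of unity. The central character of $\eta$ is that of weight $a=-1$, with trivial finite-order part. Hence $x(P_\ell)$ is the characteristic polynomial of $\mathrm{Fr}_\ell$ on $V$.

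**(R2)** (Taylor, Laumon, Weissauer; see [We], [LSZ, §10.1], and [Ne] for semisimplicity.) Let $a\geq1$. The interior cohomology $H^3_!(Y_{\overline{\mathbb Q}},\mathcal D_a(3))$ is a semisimple $\mathbb T$-module. Each eigensystem $y$ in it has a four-dimensional Galois representation $V_y$ with characteristic polynomials $y(P_\ell)$. If $V_y$ is absolutely irreducible, then it is pure and de Rham with Hodge–Tate weights $0,a+1,a+2,2a+3$, and the $y$-part of the cohomology is a sum of copies of $V_y$.

**(R3)** [LSZ, §§3.10, 8–10] For squarefree $M$ prime to $S$ there are classes $z_M\in H^4(Y_{\mathbb Q(\mu_M)},\mathcal D(3))$. Each is an integral combination of pushforwards as in §2.4, and $z_1$ localises to $z(\delta_0)$. For $y$ as in (R2) with $V_y$ absolutely irreducible, their images in $H^1(\mathbb Q(\mu_M),V_y)$ satisfy
$$\operatorname{cores}z_{M\ell}=\det\big(1-\ell^{-1}[\ell]^{-1}\mathrm{Fr}_\ell\mid V_y\big)\,z_M,$$
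where $[\ell]$ is the Frobenius element of $\mathbb Q(\mu_M)$.

The proof of this relation is local at $\ell$, so it allows our data at $S$. The images are motivic, by Kings' interpolation theorem for Eisenstein classes [LSZ, §9.1]. They therefore lie in $H^1_g$ at $p$, by [NN, Theorem B]. By purity they are unramified outside $S$.

## 3. The reciprocity law

In this section we prove Theorem C. We work with adic spaces over a finite extension $L/\mathbb Q_p$, which we enlarge when necessary.

### 3.1. The support of $\eta$

Let $\mathrm{HT}:T_p\mathcal A\otimes\widehat{\mathcal O}\to\omega_{\mathcal A^\vee}\otimes\widehat{\mathcal O}$ be the Hodge–Tate map, and put $F=\wedge^2\mathrm{HT}$. We view $F$ as a section of $\mathcal F\widehat\otimes\widehat{\mathcal O}\otimes\omega$. At infinite level, the period map $\pi_{\rm HT}$ of [Sc2] is given by the Plücker vector $h=(h_{ij})$ of $\ker\mathrm{HT}$. Up to a unit, $F(v)=v\wedge h$.

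The Lagrangian planes containing $e_3+e_4$ form a projective line. Its tube of radius $|p^k|$ is
$$\mathbb U_k=\big\{\,|h_{12}|,\ |h_{13}-h_{14}|,\ |h_{13}+h_{24}|\ \le\ |p^k|\,\|h\|\,\big\}.$$

**Lemma 3.1.1.** *Let $k\geq1$. For small enough $K_p$, there are sections $s_1,s_2$ of some $\omega^j$ on $X^*$ whose common zero locus $Z$ lies in $Y$ and in $\pi_{\rm HT}^{-1}(\mathbb U_k)$.*

*Proof.* Use an integral symplectic basis whose first vector is $e_3+e_4$. In the new coordinates, the line is cut out as a set by $h_{24}=h_{34}=0$.

By [Sc2, Lemma 2.1.1 and the proof of Theorem 4.3.1], for small $K_p$ there is a formal model of $X^*$ on which $\omega$ is ample and these two coordinates define sections modulo $p$. High powers of them lift to sections $s_1,s_2$. The boundary of $X^*$ has dimension one. So after a small perturbation, the $s_i$ are defined over a finite extension and $Z$ misses the boundary.

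On $Z$ we have $|h_{24}|,|h_{34}|<\|h\|$, and hence $|h_{14}|<\|h\|$ by the Plücker relation. Translation by $\operatorname{diag}(p^{-k},1,1,p^k)$ now moves $Z$ into the tube. ∎

The complement of $Z$ is a union of two affine schemes, so $\eta$ lifts to a class with support in $Z$. Put
$$U=\{\max|s_i|\le|p^n|\,\|h\|^j\},\qquad U'=\{\max|s_i|\ge|p^n|\,\|h\|^j\}.$$
By quasi-compactness, $U$ lies in $Y\cap\pi_{\rm HT}^{-1}(\mathbb U_k)$ for large $n$. Thus $\eta$ comes from a class $\tilde\eta\in H^2(U,U\cap U';\omega)$.

Write $U=U_1\cup U_2$, where $|h_{34}|=\|h\|$ on $U_1$ and $|h_{13}|=\|h\|$ on $U_2$. The function $F$ is invertible on $U_1\times\mathbb B$. The preimage $\tilde U_2$ of $U_2$ at infinite level is a rational subset of one of the standard affinoids of [Sc2, Theorem 3.3.18]. It is therefore affinoid perfectoid, and functions of finite level are dense on it.

### 3.2. Extension across the poles

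**Lemma 3.2.1.** *For small enough $K_p$, there is a class $\theta\in H^1(U_{\text{proét}},\mathcal F\widehat\otimes\widehat{\mathcal O}\otimes\omega^{-1})$ whose restriction to $U_1$ is $F^{-1}\log\varepsilon$.*

*Proof.* Consider the rank five part of $\wedge^2T_p\mathcal A\otimes\widehat{\mathcal O}$, and let $\mathcal N$ be the sheaf of linear forms on it that vanish at $h$. The Hodge–Tate filtration gives an exact sequence
$$0\to\omega^{-1}\otimes\widehat{\mathcal O}\xrightarrow{\ F\ }\mathcal N\to\mathcal G\otimes\widehat{\mathcal O}(-1)\to0,$$
where $\mathcal G$ is a vector bundle of rank three on $Y$. At infinite level we trivialise $\mathbb Z_p(1)$ by the Weil pairing.

The form $v\mapsto v_{12}-(h_{12}/h_{13})v_{13}$ lies in $\mathcal N(\tilde U_2)$ and is congruent to $1$ modulo $p^2$ on $\mathbb B$. Approximate its image in $\mathcal G(\tilde U_2)$ by a section of finite level, and shrink $K_p$ to fix that section. By the open mapping theorem, the section lifts to some $u\in\mathcal N(\tilde U_2)$ which is still congruent to $1$ modulo $p^2$ on $\mathbb B$. For $g\in K_p$ we then have
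$$gu=\nu(g)^{\pm1}\big(u+b(g)F\big),\qquad b(g)\in\omega^{-1}(\tilde U_2),$$
with a sign independent of $g$. The function $b(g)F/u$ is divisible by $p^2$. Hence
$$\theta_2(g)=F^{-1}\log\big(1+b(g)F/u\big)=\frac{b(g)}u\sum_{i\ge0}\frac{(-b(g)F/u)^i}{i+1}$$
is analytic on all of $\tilde U_2\times\mathbb B$. It satisfies
$$F\theta_2(g)=(g-1)\log u\mp\log\nu(g).$$
Since $F$ is not a zero divisor, $\theta_2$ is a continuous cocycle. The class defined by $\log\nu$ is $\pm\log\varepsilon$. So on $U_1\cap U_2$ the class of $\theta_2$ is $\pm F^{-1}\log\varepsilon$, and Mayer–Vietoris gives $\theta$. ∎

### 3.3. Siegel units in weight one

Consider the modular curve for $W_1$; the case of $W_2$ is identical. Let $\mathcal V_k$ be the locus where $\ker\mathrm{HT}$ is within $|p^k|$ of the line $\langle e_4\rangle$. Pairing $\mathcal{EI}_1$ with the function $w\mapsto\mathrm{HT}(w)^{-1}$ on $B_1$ gives a class in $H^1(\mathcal V_k,\omega_{\mathcal E^\vee}^{-1}\otimes\widehat{\mathcal O}(1))$.

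Over $C$, the $i$-th direct image of $\widehat{\mathcal O}(i)$ on the étale site is $\Omega^i$, and Kummer classes map to logarithmic derivatives [Sc1, Proposition 3.23, Lemma 3.24]. Our class therefore defines a section $E'$ of $\Omega^1\otimes\omega_{\mathcal E^\vee}^{-1}=\omega_{\mathcal E}$.

**Lemma 3.3.1.** *There is an integer $k$, depending only on $p$, such that $E'=E_{\Phi_1^p\otimes\operatorname{ch}(B_1)}$ on $\mathcal V_k$, up to a universal sign.*

*Proof.* The preimage of $\mathbb P^1(\mathbb Q_p)$ under $\pi_{\rm HT}$ is the closure of the ordinary locus. So we can choose a connected strict neighbourhood $\mathcal W$ of the ordinary locus of the $j$-line on which $\ker\mathrm{HT}$ is rational modulo $p$. We can then choose $k$ so that $\mathcal V_k$ lies above $\mathcal W$.

Let $\mathcal V$ be the open and closed part of the preimage of $\mathcal W$ on which $\ker\mathrm{HT}\equiv\langle e_4\rangle$ modulo $p$. The section $E'$ is defined on $\mathcal V$. Each component of $\mathcal V$ surjects onto $\mathcal W$, so it contains a punctured disc around a cusp. It is therefore enough to compare $\mathsf q$-expansions.

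On the Tate curve, $\mathrm{HT}$ is the first coordinate $u$ times the canonical differential, and $u$ is a unit on $B_1$. Approximate $1/u$ uniformly by locally constant functions. The first series in (2.2.1) then tends to the second, apart from the constant term.

The difference of the two sections is thus a form of weight one and finite level with constant $\mathsf q$-expansion. If it were non-zero, the canonical differential on the Igusa tower would descend to finite level. This contradicts Igusa's theorem that the monodromy of the tower is open in $\mathbb Z_p^\times$. ∎

### 3.4. Proof of Theorem C

Take $k$ from Lemma 3.3.1. The class $\tilde\eta\cup\theta$ lies in $H^3(U,U\cap U';\mathcal F\widehat\otimes\widehat{\mathcal O})$, and a multiple of it has coefficients in $\widehat{\mathcal O}^+$. We extend it by zero to $X^*$ and apply the primitive comparison theorem [Sc1, Theorem 3.13] to the extension by zero of $\mathcal F/p^n$. After multiplying by $p$, this gives
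$$\xi\in H^3_c(Y_L,\mathcal F\widehat\otimes\mathcal O_C),$$
where $\mathcal O_C/p^n$ is regarded as an étale sheaf on $\operatorname{Spec}L$.

By the projection formula, $\operatorname{Tr}(\xi\cup z(\delta))$ is the trace of $\iota_g^*\xi\cup\mathcal{EI}_1\cup\mathcal{EI}_2$. The map $\pi_{\rm HT}$ is invariant under $G(\mathbb A_f^p)$, so $h_{14}=0$ on the image of every $\iota_g$. The inequalities defining $\mathbb U_k$ then show that $\iota_g^{-1}(U)$ maps into $U_1$ and lies above $\mathcal V_k\times\mathcal V_k$. On this set,
$$\iota_g^*\theta=F^{-1}\log\varepsilon,\qquad F(w_1\wedge w_2)=\mathrm{HT}(w_1)\,\mathrm{HT}(w_2).$$

Up to a fixed constant, our trace is therefore $\log\varepsilon$ times the geometric trace of
$$\iota_g^*\tilde\eta\ \cup\ \mathcal{EI}_1(\mathrm{HT}^{-1})\ \cup\ \mathcal{EI}_2(\mathrm{HT}^{-1}).$$
On a smooth compactification of the surface over $C$, we have $H^4(\widehat{\mathcal O}(2))=H^2(\Omega^2)$. By Lemma 3.3.1 and multiplicativity of the Leray spectral sequence, the class above is $\pm\iota_g^*\eta\cdot E_{\Phi_1}E_{\Phi_2}$.

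On each component, the étale and coherent traces differ by a non-zero factor. This factor is unchanged by generically finite pullback, and every component maps generically finitely to $\mathbb P^1\times\mathbb P^1$. So it does not depend on $\delta$. ∎

## 4. The Hecke algebra

From now on $A$ is as in Theorem A, and $K_p$ and $\xi$ are fixed as in Theorem C.

### 4.1. The pairing with $\xi$

Let $\mathbf T$ be the pro-$p$ completion of $\mathbb T$, and put $\mathbf M=H^3(Y_{\overline{\mathbb Q}},\mathcal D(3))$. Both are compact. Let $\mathcal Z$ be the closed span of the $z(\delta)$ in $H^4(Y_{\mathbb Q_p},\mathcal D(3))$.

By Tate [Ta], $H^1(L,\mathcal O_C)$ is free of rank one over $\mathcal O_L$ up to bounded torsion, and $H^1(L,C)=L\log\varepsilon$. So
$$[z]=\operatorname{Tr}(\xi\cup z)/(\gamma\log\varepsilon)$$
is a continuous $L$-valued functional. By Theorem C and (2.4.1),
$$[tz]=x(t)[z]\quad(t\in\mathbf T,\ z\in\mathcal Z),\qquad[z_1]\ne0.\tag{4.1.1}$$

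Appendix A provides $f_0\in\mathbf T$ with $x(f_0)\ne0$ which kills the cohomology of $Y_{\overline{\mathbb Q}}$ outside degree three, and maps $H^3$ into interior cohomology. Thus $f_0z$ defines a class in $H^1(\mathbb Q_p,\mathbf M)$. Cup product with $\xi$ is a continuous $G_L$-equivariant map $\mathbf M\to\mathcal O_C$. By Hochschild–Serre, it sends this class to $\pm\operatorname{Tr}(\xi\cup f_0z)$. In particular, $x$ vanishes on the annihilator of $\mathbf M$.

### 4.2. Density of classical points

A *classical point* is an eigensystem $y$, with $y(f_0)\neq0$, that occurs in the span of the image of $\mathbf M$ in $H^3(Y_{\overline{\mathbb Q}},\mathcal D_a(3))$ for some $a\ge1$. Let $\mathbf M_y$ be the $y$-part of this span, and $k(y)$ the residue field. We call $y$ *good* if $\operatorname{Sym}^2V_y$ is absolutely irreducible.

Let $R_0$ and $\mathbf N_0$ be the images of $\mathbf T$ and $\mathbf M$ in $\prod k(y)$ and $\prod\mathbf M_y$, the products being over good points.

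**Proposition 4.2.1.**

1. *There is an open ideal $I\subset R_0$ with $I\mathbf N_0\subset p\mathbf N_0$.*
2. *The ring $R_0$ is reduced, complete, semilocal and Noetherian, and $x$ factors through it. It carries a determinant, in the sense of [Ch], that specialises to $V$ and to each $V_y$.*
3. *The kernel of $\mathbf M\to\mathbf N_0$ is killed by some $f\in\mathbf T$ with $x(f)\neq0$.*

*Proof.* The local system $\mathcal D/p$ is constant. So $\mathbf T$ and the Galois group act on $\mathbf M/p$ through their actions on the finite group $H^3(Y_{\overline{\mathbb Q}},\mathbb F_p(3))$. This proves (1).

By density of polynomials, $\mathcal D$ is an inverse limit of lattices $\mathcal L_n\subset\bigoplus_{a=1}^n\mathcal D_a$. Suppose that $\mu\in\mathbf M$ vanishes at every classical point. By (R2), $f_0^2\mu$ is torsion in each $H^3(Y_{\overline{\mathbb Q}},\mathcal L_n)$. That torsion comes from $H^2$ with finite coefficients, so $f_0^3\mu=0$.

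Let $R_1$ be the image of $\mathbf T$ in the product over all classical points. By the last paragraph and §4.1, $x$ factors through $R_1$. The first paragraph shows that $R_1$ is semilocal. The determinants of the $V_y$ glue over $R_1$ by Chebotarev's theorem [Ch, Example 2.32]. Together with the similitude character they generate $R_1$ topologically, so $R_1$ is Noetherian [Ch, Proposition 3.7].

Absolute irreducibility of the symmetric square is an open condition on $\operatorname{Spec}R_1[1/p]$, and it holds at $x$. Choose $f_1$ which vanishes where it fails and has $x(f_1)\neq0$. This proves (2), and (3) holds with $f=f_0^3f_1$. ∎

For $z\in\mathcal Z$, let $\bar z\in H^1(\mathbb Q_p,\mathbf N_0)$ be the image of $f_0z$. Composing cup product with $f$ and rescaling, we obtain a bounded continuous $G_L$-equivariant map $\beta:\mathbf N_0\to C$ such that
$$\beta_*(r\bar z)=x(r)[z]\qquad(r\in R_0,\ z\in\mathcal Z).\tag{4.2.2}$$
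Here we identify $H^1(L,C)$ with $L$.

## 5. Kolyvagin primes

### 5.1. Patched Galois groups

Fix a non-principal ultrafilter on $\mathbb N$. An *ultraprime* is a sequence $q=(q_n)$ of primes with $q_n\equiv1\bmod p^{n+1}$. Let $F_0$ be the number field cut out by $\mathbf M/p$ and $A[p]$.

For a finite set $\Sigma$ of ultraprimes, let $G_n$ be the Galois group over $\mathbb Q$ of the maximal pro-$p$ extension of $F_0$ unramified outside $S$, infinity and the $q_n$. The $G_n$ have boundedly many generators. Each sequence of homomorphisms from the $G_n$ to a fixed finite group defines a finite quotient of their ultraproduct. Let $G_\Sigma$ be the inverse limit of these quotients. It is topologically finitely generated.

For finite $p$-primary coefficients, $H^1(G_\Sigma,-)$ is the ultraproduct of the usual Galois cohomology groups. Poitou–Tate duality and the Greenberg–Wiles formula therefore hold for $G_\Sigma$; compare [Sw].

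The decomposition group at $q\in\Sigma$ is generated by commuting elements $\varphi_q$ (Frobenius) and $\sigma_q$ (inertia). The characters of conductor $q_n$ and order $p^n$ give $\lambda_q:G_\Sigma\to\mathbb Z_p$. We normalise so that $\lambda_q(\sigma_q)=1$ and $\lambda_q(\varphi_q)=0$.

Consider a free module, unramified at $q$, on which $\operatorname{coker}(1-\varphi_q)$ is free of rank one. Its local $H^1$ has two coordinates,
$$a_q(w)=-\operatorname{adj}(1-\varphi_q)\,w(\varphi_q),\qquad b_q(w)=w(\sigma_q),$$
where $\operatorname{adj}$ denotes the adjugate. Both lie in the line $\ker(1-\varphi_q)$, which we trivialise. The unramified classes are those with $b_q=0$.

### 5.2. Choosing the primes

Call $p$ *large* if $p\ge5$ and the image of Galois on $T_pA$ is $\mathrm{GSp}_4(\mathbb Z_p)$. The closed second derived subgroup $G''$ of $G_\Sigma$ has open image in $\mathrm{Sp}(V)$. In this image, fix a regular unipotent element $\tau$ and an element $\tau^*$ without eigenvalue $1$. If $p$ is large, take $\tau$ regular modulo $p$ and $\tau^*=-1$.

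We call $\Sigma$ *admissible* if, for all $q,q'\in\Sigma$:

- $\varphi_q$ acts on $V$ as $\tau$;
- $\varphi_q$ has distinct eigenvalues on $V_y$ for every good $y$;
- $\lambda_q$ vanishes on $G_{\mathbb Q_p}$ and on $\varphi_{q'}$.

**Lemma 5.2.1.** *Let $\Sigma$ be admissible, and take finitely many non-zero classes in $H^1(G_\Sigma,V)$. There is a new ultraprime $q$ such that $\Sigma\cup\{q\}$ is admissible and $a_q$ is non-zero on each class. If $p$ is large, the same holds for two non-zero classes in $H^1(G_\Sigma,A[p])$.*

*Proof.* Let $J$ be the kernel of $G''$ on $V$, and lift $\tau$ to $G''$. We look for a suitable element of $\tau J$.

We have $V^{G''}=0$, and $H^1(G''/J,V)=0$ because $\mathfrak{sp}_4$ is semisimple. So each class restricts to a non-zero homomorphism on $J$, and its image spans $V$. The condition $a_q\ne0$ is therefore open and dense in $\tau J$. For $A[p]$ with $p$ large, use $-1\in G''/J$ instead. Each class then excludes a subset of measure $1/p$, and a non-empty open set remains.

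Let $y$ be good. Since $V_y$ is essentially self-dual with irreducible symmetric square, it is symplectic. Its projective image is infinite, by the Hodge–Tate weights, and acts irreducibly on $\mathfrak{sp}_4$. So the Zariski closure of its image contains $\mathrm{Sp}_4$.

As $J$ is normal, its image on $V_y$ is either central or Zariski dense in $\mathrm{Sp}_4$. In the first case, taking Lie algebras would give a non-zero equivariant map $\mathfrak{sp}(V)\to\mathfrak{sp}(V_y)$. This is impossible, since both are absolutely irreducible and their Hodge–Tate weights differ. Having distinct eigenvalues on $V_y$ is therefore open and dense in $\tau J$. There are countably many $y$, so Baire's theorem gives an element that satisfies all our conditions.

For each $n$, lift its image in a finite quotient to an automorphism that fixes all metabelian extensions of $\mathbb Q$. Let these quotients exhaust $G_\Sigma$ along the ultrafilter. Choose $q_n$ with this Frobenius, and split in the field generated by $\mu_{p^{n+1}}$, $p^{1/p^n}$, and $\mu_{q'_n}$ and $(q'_n)^{1/p^n}$ for $q'\in\Sigma$. ∎

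The local cohomology of $V$ vanishes at the primes of $S$ other than $p$. At $p$, the group $H^1$ has dimension $4$, and $H^1_f=H^1_g$ is the Kummer image, of dimension $2$ [BK, Example 3.11]. Write $\mathsf s$ for localisation to $H^1(\mathbb Q_p,V)/H^1_f$.

**Proposition 5.2.2.** *There is an admissible set $\Sigma=Q\cup\{r_1,r_2\}$ with the following properties.*

1. *The maps $a_Q=(a_q)_{q\in Q}$, $\mathsf s$, $b_{r_1}$ and $b_{r_2}$ are coordinates on $H^1(G_\Sigma,V)$.*
2. *The forms $a_{r_1},a_{r_2}$ are independent on the plane $a_Q=b_{r_1}=b_{r_2}=0$.*
3. *If $w_i$ is the basis vector dual to the coordinate $b_{r_i}$, then $b_q(w_i)\neq0$ for all $q\in Q$.*

*Proof.* For admissible $Q$, let $\operatorname{Sel}_Q$ be the Selmer group with Kummer conditions at $S$ and $a_q=0$ at $Q$. Its dual Selmer group has the same dimension. If these groups are non-zero, choose $q$ with $a_q\ne0$ on one class from each. By global reciprocity, a class satisfying the old conditions away from $q$ is then unramified at $q$. So $\operatorname{Sel}_{Q\cup\{q\}}$ is the kernel of $a_q$ on $\operatorname{Sel}_Q$. Continue until $\operatorname{Sel}_Q=0$. If $p$ is large, run this procedure with $A[p]$; vanishing for $A[p]$ implies vanishing for $V$.

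For any $r_1,r_2$, the map in (1) is now injective. It is bijective because the Greenberg–Wiles formula gives
$$\dim H^1(G_\Sigma,V)\ge2+|\Sigma|.\tag{5.2.3}$$
The plane in (2) lies in $H^1(G_Q,V)$. Choose $r_1$ with $a_{r_1}$ non-zero on it, and then $r_2$ with $a_{r_2}$ non-zero on the kernel of $a_{r_1}$.

For each $q\in Q$, the dual Selmer group relaxed at $q$ contains a non-zero class $w_q^*$. We also require $a_{r_i}(w_q^*)\ne0$. The local pairing of $w_i$ with $w_q^*$ is then non-zero at $r_i$, and zero away from $r_i$ and $q$. So it is non-zero at $q$, which proves (3). ∎

Finally, for each $q\in\Sigma$ we choose a companion ultraprime $q^*$. Its Frobenius is a lift of $\tau^*$ that fixes all metabelian extensions, multiplied by a generator of inertia at $q$. By Kummer theory, $\lambda_{q^*}$ vanishes on $G_{\mathbb Q_p}$. After rescaling, $\lambda_{q^*}(\varphi_{q'})$ is $1$ for $q'=q$ and $0$ for the other $q'\in\Sigma$.

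Let $\Sigma^*$ be the set of companions, and put $\mathbf G=G_{\Sigma\cup\Sigma^*}$. The local cohomology of $V$ at each $q^*$ vanishes, so $H^1(\mathbf G,V)=H^1(G_\Sigma,V)$.

## 6. A linear relation in families

### 6.1. The family of Galois representations

The element $\varphi_q$ has eigenvalue $1$ at $x$, but not necessarily at nearby points. We correct this by a twist.

For each $q\in\Sigma$, adjoin to $R_0$ a root $\alpha_q$ of the characteristic polynomial of $\varphi_q$. Extend $x$ by $x(\alpha_q)=1$. Let $R$ be the local factor containing $x$, and put $\mathbf N=\mathbf N_0\otimes_{R_0}R$. The points of $R$ above good points are again called good. By the second admissibility condition, $R$ embeds in $\prod k(y)$ and $\mathbf N$ embeds in $\prod\mathbf M_y$. In particular, $R$ is reduced.

The ring $R$ is free over a local factor of $R_0$. Choose a basis $(\rho_i)$, and extend $\beta$ by $\beta(\sum \mu_i\rho_i)=\sum x(\rho_i)\beta(\mu_i)$. Then (4.2.2) holds for all $r\in R$.

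Define $\psi=\prod_{q\in\Sigma}\alpha_q^{-\lambda_{q^*}}:\mathbf G\to R^\times$. This character is trivial at $x$ and on $G_{\mathbb Q_p}$, and $\psi(\varphi_q)=\alpha_q^{-1}$.

Let $\mathfrak A$ be the image of $R[[\mathbf G]]$ in $\operatorname{End}(\mathbf N)$. By (R2) it is a Cayley–Hamilton algebra. So it is finite over $R$ [WE, Proposition 3.6], and Azumaya near $x$ [Ch, Corollary 2.23].

Near $x$, the element $\operatorname{adj}(\alpha_q-\varphi_q)$ has rank one, and some left multiple $e$ of it has non-zero trace at $x$. Put
$$\mathbf V=\mathfrak Ae,\qquad\mathbf P=e\mathbf N.$$
Near $x$, the module $\mathbf V$ is free of rank four, with fibres $V$ and $V_y$. By Morita equivalence and the finiteness of $\mathfrak A$, a single element not vanishing at $x$ kills the kernel and cokernel of $\mathbf V\otimes_R\mathbf P\to\mathbf N$.

Put $\mathcal H_p=H^1(\mathbb Q_p,\mathbf V)$ and $\mathcal H=H^1(\mathbf G,\mathbf V(\psi))$. At every closed point near $x$, the local $H^1$ has dimension at least $4$. The bound (5.2.3) also holds at such points, because each $\varphi_q$ has eigenvalue $1$ on $\mathbf V(\psi)$.

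Lemma B.2 therefore applies. Near $x$, the modules $\mathcal H_p$ and $\mathcal H$ are free and commute with specialisation, and
$$H^1(\mathbb Q_p,\mathbf N)=\mathcal H_p\otimes_R\mathbf P.\tag{6.1.1}$$
Since $\mathbf P\subset\prod e\mathbf M_y$, identities in this module can be checked at good points near $x$.

### 6.2. The local condition at $p$

Let $\mathcal R^\circ$ be the $p$-adic completion of $R[I/p]$. Then $\mathcal R=\mathcal R^\circ[1/p]$ is an affinoid algebra. By Proposition 4.2.1(1), $\mathcal R^\circ$ acts on $\mathbf N$ and $\mathbf P$, and the good points extend to $\mathcal R$.

The functional $\beta_*$ is bounded and $[z_1]\neq0$. So (4.2.2) shows that $x$ extends to $\mathcal R$, and (4.2.2) then holds for all $r\in\mathcal R$.

**Lemma 6.2.1.** *There are $k_1,k_2\in\mathcal H_p\otimes_R\mathcal R$ such that:*

1. *at $x$ they form a basis of $H^1_f(\mathbb Q_p,V)$;*
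2. *$\beta_*(k_i\otimes\mu)=0$ for all $\mu\in\mathbf P$;*
3. *for good $y$ near $x$, the image of $H^1_g(\mathbb Q_p,V_y)$ in $H^1(\mathbb Q_p,V_y)/\langle k_1,k_2\rangle$ lies in a line.*

*Proof.* Put $\mathbf V_{\mathcal R}=\mathbf V\otimes_R\mathcal R$ and $\mathcal S=H^1(\mathbb Q_p,\mathbf V_{\mathcal R}\widehat\otimes C)$. An open subgroup of Galois acts trivially on $\mathbf V/I^2\mathbf V$, so $\mathbf V_{\mathcal R}$ is a locally analytic Banach representation.

We apply Sen theory for such representations [RC, §2]. For a large finite Galois extension $L'/\mathbb Q_p$, it gives a functorial Banach $L'$-space $D_{\rm Sen}$ with an operator $\Theta$, such that
$$D_{\rm Sen}\widehat\otimes_{L'}C=\mathbf V_{\mathcal R}\widehat\otimes C,\qquad H^1(L',\mathbf V_{\mathcal R}\widehat\otimes C)=\operatorname{coker}\Theta.$$
Finitely many elements of $D_{\rm Sen}$ generate $\mathbf V_{\mathcal R}\widehat\otimes C$ over $\mathcal R\widehat\otimes C$. Applying a continuous projection $C\to L'$ shows that they generate $D_{\rm Sen}$ over $\mathcal R\otimes L'$. The same projection shows that $D_{\rm Sen}$ is right exact. Thus $\mathcal S$ is finite over $\mathcal R$, with fibres $H^1(\mathbb Q_p,V_y\otimes C)$.

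The Hodge–Tate weights of $V$ are $0,0,1,1$. So $H^1(\mathbb Q_p,V\otimes B_{\rm dR}^+)=H^1(\mathbb Q_p,V\otimes C)$, and this group has dimension $2$. The kernel of the map to it from $H^1(\mathbb Q_p,V)$ is $H^1_g=H^1_f$ [BK, §3.8].

Hence $\mathcal H_p\otimes\mathcal R\to\mathcal S$ is surjective at $x$, and so near $x$. Its kernel therefore surjects onto $H^1_f(\mathbb Q_p,V)$. Choose $k_1,k_2$ in this kernel satisfying (1).

For $\mu\in\mathbf P$, the map $v\mapsto\beta(v\mu)$ extends to an equivariant map $\mathbf V_{\mathcal R}\widehat\otimes C\to C$. This proves (2).

At a good point near $x$, the map $H^1(\mathbb Q_p,V_y)\to H^1(\mathbb Q_p,V_y\otimes C)$ is surjective. Its target is non-zero, because $0$ is a weight of $V_y$. Its kernel contains $k_1$ and $k_2$. It also contains $H^1_g$, because de Rham extensions are Hodge–Tate. This proves (3). ∎

Over $\mathcal R$ near $x$, we extend $\mathsf s$ to be the map to $(\mathcal H_p\otimes\mathcal R)/\langle k_1,k_2\rangle$, which is free of rank two. The three conditions of Proposition 5.2.2 are open, so they hold for $\mathcal H$ near $x$. Define a square matrix $\mathsf X$ by
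$$b_Q=\mathsf X\,a_Q\qquad\text{on the submodule }\ \mathsf s=b_{r_1}=b_{r_2}=0.$$

### 6.3. Derivative classes

Let $P\subset\Sigma$, and let $M_n$ be the product of the $q_n$ for $q\in P\cup\Sigma^*$. Corestrict $z_{M_n}$ to the compositum of the fields of conductor $q_n$ and degree $p^n$. Apply Shapiro's lemma and pass to the limit. The group rings become $\mathbb Z_p[[t_q:q\in P\cup\Sigma^*]]$, on which $\mathbf G$ acts by $\prod(1+t_q)^{\lambda_q}$.

The prime $p$ splits completely in these fields, so every local component at $p$ is a combination of classes $z(\delta)$. Locally, we therefore obtain a power series $z_P\in\mathcal Z[[t]]$.

Put $t_P=\prod_{q\in P}t_q$. In $\bar z_P$, substitute $t_{q^*}=\alpha_q^{-1}-1$, and let $\kappa_P\in H^1(\mathbb Q_p,\mathbf N)$ be the coefficient of $t_P$. Let $d_P$ be the value of $[\,\cdot\,]$ on the coefficient of the monomial $t_P$ in $z_P$. Since $x(\alpha_q)=1$, equation (4.2.2) gives
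$$\beta_*(r\kappa_P)=x(r)\,d_P\qquad(r\in\mathcal R).\tag{6.3.1}$$
The norm relations (R3) hold at good points. By (6.1.1) they give
$$d_\varnothing=\det(1-\tau^*)^{|\Sigma|}\,[z_1]\ne0.\tag{6.3.2}$$

Now fix a good point $y$ near $x$ and a projection $\mathbf M_y\to V_y$. The classes $f_0z_M$ take values in a fixed lattice, so the same limit can be taken globally. We obtain classes $z_{P,y}$ over the power series ring, and classes $\kappa_{P,y}\in H^1(\mathbf G,V_y(\psi))$. The localisation of $\kappa_{P,y}$ at $p$ is the specialisation of $\kappa_P$.

**Lemma 6.3.3.** *We have $b_q(\kappa_{P,y})=0$ for $q\notin P$. For $q\in P$ we have*
$$a_q(\kappa_{P,y})=0,\qquad b_q(\kappa_{P,y})=a_q(\kappa_{P\setminus q,y}).$$

*Proof.* Choose finitely many $g_i\in G''$ with no common fixed vector in $V_y$, and a linear retraction of $v\mapsto((g_i-1)v)_i$. Represent each class by the unique cocycle whose values at the $g_i$ are killed by this retraction. The norm relation is then an identity of cocycles:
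$$z_{P,y}|_{t_q=0}=\det(1-\varphi_q)\,z_{P\setminus q,y}.$$
The determinant is a non-zero polynomial in $t_{q^*}$ alone, and it vanishes after our substitution. So the substituted cocycle is divisible by $t_P$, and its leading coefficient $\kappa_{P,y}$ is indeed a cocycle. It is unramified at each $q\in\Sigma\setminus P$.

Let $q\in P$, and work before the substitution. The operator $\sigma_q-1=t_q$ is injective, and $\varphi_q-1$ is injective modulo $t_q$. So the local $H^1$ at $q$ vanishes, and there is a vector $v$ with
$$z_{P,y}(\sigma_q)=t_qv,\qquad z_{P,y}(\varphi_q)=(\varphi_q-1)v.$$
The norm relation gives
$$v|_{t_q=0}=-\operatorname{adj}(1-\varphi_q)\,z_{P\setminus q,y}(\varphi_q).$$
Now substitute and take leading coefficients. This gives the formula for $b_q$. The formula for $a_q$ follows because $\operatorname{adj}(1-\varphi_q)(\varphi_q-1)$ becomes zero. ∎

### 6.4. The relation

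**Theorem 6.4.1.** *We have $d_\varnothing=\det(-\mathsf X(x))\cdot d_Q$.*

*Proof.* Let $y$ be a good point near $x$. By §2.5, the classes $\kappa_{P,y}$ lie in $H^1_g$ at $p$. By Lemma 6.2.1(3), the vectors $\mathsf s(\kappa_{P,y})$ therefore lie in one line.

By Proposition 5.2.2(2), one of the forms $a_{r_i}$ is non-zero on the corresponding line in the plane $a_Q=b_{r_1}=b_{r_2}=0$. Say it is $a_{r_1}$. Consider the classes for which $b_{r_2}=0$ and $\mathsf s$ lies in our line. By Proposition 5.2.2(3) and Lemma 6.3.3, we may apply Lemma B.1 to this subspace. It gives
$$\mathsf s(\kappa_{\varnothing,y})=\det(-\mathsf X(y))\,\mathsf s(\kappa_{Q,y}).$$

This holds for all good $y$ near $x$ and all projections $\mathbf M_y\to V_y$. So, near $x$, the image of $\kappa_\varnothing-\det(-\mathsf X)\kappa_Q$ in $\mathbf P^{\oplus2}$ is zero. Clearing denominators, we find $r\in\mathcal R$ with $x(r)\ne0$, and $\mu_1,\mu_2\in\mathbf P[1/p]$, such that
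$$r\kappa_\varnothing-r\det(-\mathsf X)\,\kappa_Q=k_1\otimes\mu_1+k_2\otimes\mu_2.$$
Apply $\beta_*$, using (6.3.1) and Lemma 6.2.1(2). ∎

## 7. Finiteness of the Tate–Shafarevich group

### 7.1. Every prime

**Theorem 7.1.1.** *For every prime $p$, the group $\operatorname{Sel}_{p^\infty}(A/\mathbb Q)$ is finite.*

*Proof.* By Theorem 6.4.1 and (6.3.2), the matrix $\mathsf X(x)$ is invertible. A class in $H^1_f(\mathbb Q,V)$ has $\mathsf s=0$, and $b_q=0$ for all $q\in\Sigma$. So $\mathsf X(x)a_Q=0$, and hence $a_Q=0$. By Proposition 5.2.2(1), the class is zero. ∎

### 7.2. Proof of Theorem B

Here $p$ is large, and we chose $Q$ so that $\operatorname{Sel}_Q$ vanishes for $A[p]$.

Let $\mathcal L\subset H^1(G_Q,T_pA)$ be the group of classes that satisfy the Kummer conditions at $S$. The dual of $\operatorname{Sel}_Q$ with coefficients $A[p^\infty]$ has no $p$-torsion, so it is zero. By Poitou–Tate duality, $a_Q:\mathcal L\to\mathbb Z_p^Q$ is therefore bijective, and the cokernel of $b_Q:\mathcal L\to\mathbb Z_p^Q$ is dual to $\operatorname{Sel}_{p^\infty}(A/\mathbb Q)$. Thus
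$$\operatorname{length}\operatorname{Sel}_{p^\infty}(A/\mathbb Q)=v_p(\det\mathsf X(x)).\tag{7.2.1}$$

Since $\eta$ and $\Phi$ are spherical at $p$, we can make the choices of §2.4 explicitly. We leave $\eta$ unchanged and take $\Phi_i^p$ to be a prime-to-$p$ multiple of $(p-\langle p\rangle)^{-1}$ applied to the original function.

The $H(\mathbb Z_p)$-translates of $B_1\times B_2$ partition the set of pairs of primitive vectors, and they all have the same period. By (2.2.2), there is a constant $\gamma_p\neq0$, independent of $\delta$, with
$$\mathcal P(\eta,\delta)=\gamma_p\,\mathcal P^{\rm sph}(\delta).$$
Here $\mathcal P^{\rm sph}(\delta)$ is the period over $\Omega$, at level prime to $p$, against the functions $(p-\langle p\rangle)\Phi_i^p\otimes\operatorname{ch}(\mathbb Z_p^2)$.

These Eisenstein series are $p$-integral, by their $\mathsf q$-expansions. The class $\iota_g^*\eta$ extends to a smooth toroidal model over $\mathbb Z_p$, because $\eta$ is $p$-integral and $g$ is prime to $p$. Hence $\mathcal P^{\rm sph}(\delta)\in\mathbb Z_p$ for all $\delta$, and so $d_Q\in\gamma_p\mathbb Z_p$.

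On the other hand, $\tau^*=-1$, so (6.3.2) shows that $d_\varnothing$ is a unit multiple of $\gamma_p\mathcal P(\eta,\Phi)$. Theorem 6.4.1 now gives $v_p(\det\mathsf X(x))\le v_p(\mathcal P(\eta,\Phi))$, and we conclude by (7.2.1). ∎

### 7.3. Proof of Theorem A

By Theorem 7.1.1, $A(\mathbb Q)$ and all the groups $\text{Ш}(A/\mathbb Q)[p^\infty]$ are finite. For almost all $p$, the hypotheses of Theorem B hold and $\mathcal P(\eta,\Phi)$ is a $p$-adic unit. For these $p$ we have $\text{Ш}(A/\mathbb Q)[p^\infty]=0$. ∎

## Appendix A. Cohomology outside the middle degree

**Proposition A.1.** *There is $f_0\in\mathbf T$, with $x(f_0)\ne0$, that has the following property. For every finite smooth $\mathbb Z_p[K_p]$-module $\Lambda$, it kills $H^i(Y_{\overline{\mathbb Q}},\Lambda)$ for $i\neq3$, and it kills the cokernel of $H^3_c\to H^3$.*

*Proof.* Choose a finitely generated abstract subgroup $\Gamma\subset\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q^{\rm ab})$ with Zariski dense image in $\mathrm{Sp}(V)$. Let $\mathfrak c\subset\mathbb Z_p[\Gamma]$ be the common annihilator of all $\overline{\mathbb Q}_p$-representations that have dimension at most $2$, or are orthogonal of dimension $4$.

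Call a collection of $\Gamma$-modules *small* if one power of $\mathfrak c$ kills them all. Smallness is preserved by subquotients, by duals and by boundedly many extensions.

*Step 1: the groups in the statement are small.* The $\mathbb Z_p$-cohomology of a modular curve, with or without supports, is torsion-free. Rationally it has a filtration of bounded length whose pieces are sums of representations of dimension at most $2$ and determinant $1$ on $\Gamma$. A tensor product of two such representations of dimension $2$ is orthogonal. So the cohomology modulo $p^n$ of modular curves, and of products of two of them, is small.

At principal level, the locus of products of elliptic curves in the Siegel threefold is a disjoint union of products of two modular curves. Its complement is finite over the moduli space of genus two curves, so it is affine [Ig1]. By Artin vanishing, $H^i_c$ of the threefold injects into $H^i_c$ of this locus for $i\le2$.

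The boundary strata of Igusa's compactification [Ig2] are elliptic modular surfaces, rational curves and points. The Leray spectral sequence expresses the cohomology of such a surface through the cuspidal fibres and through local systems on a modular curve. These local systems become constant at higher level. So the boundary cohomology is small as well.

Hochschild–Serre extends both conclusions to arbitrary $\Lambda$. The boundary exact sequence and Poincaré duality finish this step.

*Step 2: $\mathfrak c$ does not kill $V$.* For $g_i,h_i\in\Gamma$, put $u_i=g_i-g_i^{-1}$ and consider the Capelli element
$$\sum_{\varpi\in S_7}\operatorname{sgn}(\varpi)\,u_{\varpi(1)}h_1u_{\varpi(2)}\cdots h_6u_{\varpi(7)}.$$
It is alternating in the seven $u_i$. Since $\dim\mathfrak{so}_4=6$ and $\dim M_2=4$, it lies in $\mathfrak c$.

On $V$, the elements $g-g^{-1}$ span $\mathfrak{sp}_4$, which has dimension $10$. Choose seven independent $u_i$. Since $\Gamma$ spans $\operatorname{End}(V)$, the Capelli element is non-zero on $V$ for suitable $h_i$.

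*Step 3: passage to Hecke operators.* Let $g\in\Gamma$. By (R1), Chebotarev's theorem and the compactness of $\mathbf T$, there is a monic $P_g\in\mathbf T[X]$ such that $P_g(g)$ kills all our groups and $x(P_g)$ is the characteristic polynomial of $g$ on $V$. Put
$$\mathfrak E=\mathbf T[\Gamma]/(\mathfrak c,\ P_g(g):g\in\Gamma).$$
By the Amitsur–Levitzki theorem, $\mathfrak E$ satisfies the standard identity of degree $8$. All words in its generators are integral over $\mathbf T$. By Shirshov's theorem [Ro, §4.2], it is a finite $\mathbf T$-module.

Suppose that $\mathfrak E\otimes_{\mathbf T,x}\overline{\mathbb Q}_p$ has a simple module $W$. Then $\dim W\le4$. Let $\mathbb H$ be the Zariski closure of $\Gamma$ in $\mathrm{Sp}(V)\times\mathrm{GL}(W)$. For $(g,g')\in\mathbb H$, the characteristic polynomial of $g$ kills $g'$. So $\mathbb H$ does not contain $\mathrm{Sp}(V)\times1$.

By Goursat's lemma, $W$ is a twist of $V$ by a character of $\mathbb H$. The condition on characteristic polynomials, applied to generic elements of each component, makes this character trivial. This contradicts Step 2.

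By Nakayama's lemma, some $f\in\mathbf T$ with $x(f)\neq0$ is zero in $\mathfrak E$. By Step 1, a power of $f$ has the required property. ∎

## Appendix B. Two lemmas of linear algebra

**Lemma B.1.** *Let $W$ be a vector space over an infinite field, with linear forms $\mathsf s$ and $a_q,b_q$ for $q\in Q\cup\{r\}$. Suppose that $(a_Q,\mathsf s,b_r)$ are coordinates on $W$. Let $w$ and $w'$ be the basis vectors dual to $\mathsf s$ and $b_r$. Assume that $a_r(w)\neq0$, and that $b_q(w')\ne0$ for all $q\in Q$. Write $b_Q=\mathsf Xa_Q$ on the subspace $\mathsf s=b_r=0$.*

*If vectors $\kappa_P\in W$, for $P\subset Q\cup\{r\}$, satisfy the relations of Lemma 6.3.3, then $\mathsf s(\kappa_\varnothing)=\det(-\mathsf X)\,\mathsf s(\kappa_Q)$.*

*Proof.* On the hyperplane $b_r=0$, write $b_Q=\mathsf Xa_Q+v\,\mathsf s$. Suppose first that every entry of $v$ is non-zero, and consider only $P\subset Q$.

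A solution of the relations with $\mathsf s(\kappa_Q)=0$ is zero. Indeed, $\kappa_Q=0$. If $\kappa_{P'}=0$ for all $P'\supsetneq P$, then $a_Q(\kappa_P)=0$. For $q\notin P$ we then have $0=b_q(\kappa_P)=v_q\,\mathsf s(\kappa_P)$, so $\kappa_P=0$.

There is also an explicit solution with $\mathsf s(\kappa_Q)=1$. Put $J=Q\setminus P$, let $\mathsf X_J$ be the principal submatrix, and set
$$\mathsf s(\kappa_P)=\det(-\mathsf X_J),\qquad a_J(\kappa_P)=\operatorname{adj}(-\mathsf X_J)\,v_J,\qquad a_P(\kappa_P)=0.$$
Then $b_J(\kappa_P)=0$. For $q\in P$, Cramer's rule shows that $b_q(\kappa_P)$ and $a_q(\kappa_{P\setminus q})$ both equal
$$v_q\det(-\mathsf X_J)+\mathsf X_{q,J}\operatorname{adj}(-\mathsf X_J)\,v_J.$$
Every solution is a multiple of this one, which proves the formula in this case.

In general, the vectors $\kappa_P+\lambda\kappa_{P\cup\{r\}}$ satisfy the relations at $Q$ and lie in the hyperplane $b_r=\lambda a_r$. For this hyperplane, $\mathsf X$ and $v$ are rational in $\lambda$ and regular at $0$, and
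$$v_q(\lambda)=b_q(w)+\frac{\lambda\,a_r(w)}{1-\lambda\,a_r(w')}\,b_q(w').$$
These entries are non-zero for almost all $\lambda$. So the formula holds for almost all $\lambda$, and hence for $\lambda=0$. ∎

**Lemma B.2.** *Let $R$ be a reduced complete local Noetherian $\mathbb Z_p$-algebra with finite residue field, and let $x$ be a closed point of $R[1/p]$. Let a topologically finitely generated profinite group $\Gamma$ act continuously on a finite $R$-module $T$ that is free near $x$. Suppose that $H^0(\Gamma,T_x)=0$, and that $\dim H^1(\Gamma,T_y)\ge\dim H^1(\Gamma,T_x)$ for all closed points $y$ near $x$.*

*Then, near $x$, the module $H^1(\Gamma,T)$ is free, and $H^1(\Gamma,T\otimes_RN)=H^1(\Gamma,T)\otimes_RN$ for every compact $R$-module $N$.*

*Proof.* A cocycle is determined by its values on $n$ generators of $\Gamma$. Each relation imposes a condition given by an element of $\operatorname{Hom}_R(T^n,T)$, and finitely many of these elements generate the others. So there is a complex $T\to T^n\to T^{n'}$ that computes $H^0$ and $H^1$ after tensoring with any compact $N$.

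The first map is split injective near $x$. By hypothesis and semicontinuity, the second has constant rank near $x$. Since $R[1/p]$ is reduced and Jacobson, the complex splits near $x$. ∎
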